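\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{remi}{Remark}

\newcommand{\exh}{\mathrm{ex}_{\mathrm{hom}}}
\newcommand{\Mark}{\mathrm{Mark}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\long\def\Restate#1#2#3#4{\medskip\par\noindent{\bf #1 \ref{#2} #3} {\it #4}\par\medskip}

\begin{document}

\title{The universal Tur\'an exponent of $2$--complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every finite $2$--complex $S$, a $3$--graph on $n$ vertices with no homeomorphic copy of $S$ has $O\big(n^{5/2}\sqrt{\log n/\log\log n}\big)$ triples. The universal Tur\'an exponent of $2$--complexes is therefore $5/2$, as conjectured. The best previous upper bound known to us, due to Sankar, was $8/3$.

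We also show that $n^{5/2+\epsilon}$ triples force a homeomorphic copy whose size depends only on $S$ and $\epsilon$. The proof fills cycles with chains of squares, loosely resembling a construction used by Behrstock--Falgas-Ravry--Hagen--Susse in random graphs.
\end{abstract}

\section*{Introduction}
How many triples force a triple system to contain a topological copy of a given two-dimensional complex? We answer this question at the level of exponents.

\subsection*{Homeomorphs}
A $3$--graph $H$ determines a simplicial complex whose triangles are its triples. A \emph{homeomorph} in $H$ of a finite $2$--complex $S$ is a subcomplex homeomorphic to $S$. Let $\exh(n,S)$ be the largest number of triples in an $n$--vertex $3$--graph containing no homeomorph of $S$.

For graphs, Mader \cite{Mader} showed that linearly many edges force a subdivision of any fixed graph. In dimension two, the starting point is the following.

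\begin{thmi}[Brown--Erd\H{o}s--S\'os; \cite{BES}]
For the $2$--sphere, $\exh(n,\mathbb S^2)=\Theta(n^{5/2})$.
\end{thmi}

Linial \cite{Linial} raised the problem for other complexes. Keevash, Long, Narayanan and Scott \cite{KLNS} discovered that one exponent smaller than $3$ serves for all of them: $\exh(n,S)=O(n^{14/5})$ for every $S$. They also recorded the conjecture that $14/5$ can be replaced by $5/2$. This was confirmed for closed orientable surfaces by Kupavskii, Polyanskii, Tomon and Zakharov \cite{KPTZ}, and for all closed surfaces by Sankar \cite{Sankar1}. For general $S$, the best bound we know of is Sankar's $O(n^{8/3})$ \cite{Sankar2}.

\subsection*{The universal exponent}
The \emph{Tur\'an exponent} of $S$ is
\[\limsup_{n\to\infty}\frac{\log\exh(n,S)}{\log n},\]
and the \emph{universal exponent} is its supremum over all finite $2$--complexes. The results above place the universal exponent between $5/2$ and $8/3$. We determine it.

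\Restate{Corollary}{cor:exponent}{(The universal exponent is $5/2$).}
{There is an absolute constant $C$ such that, for every $2$--complex $S$ with at most $t$ simplices and every $n\geq3$,
\[\exh(n,S)\leq C\,t^6\,n^{5/2}\sqrt{\frac{\log n}{\log\log n}}.\]
In particular, $\exh(n,S)=n^{5/2+o(1)}$ whenever $S$ contains a $2$--sphere.}

\begin{remi}[The logarithmic factor]
In its strongest form, the conjecture in \cite{KLNS} asserts that $\exh(n,S)=O(n^{5/2})$. We do not prove this: our bound is larger by the factor $\sqrt{\log n/\log\log n}$. Remark~\ref{rem:log} identifies the step responsible.
\end{remi}

\subsection*{Small homeomorphs}
Kostochka and Pyber \cite{KP} showed that a graph with $n^{1+\epsilon}$ edges contains a subdivided clique of bounded size. Our method gives the two-dimensional counterpart.

\Restate{Corollary}{cor:small}{(Homeomorphs of bounded size).}
{Let $S$ be a $2$--complex with at most $t$ simplices and let $0<\epsilon<1$. For large $n$, every $n$--vertex $3$--graph with at least $n^{5/2+\epsilon}$ triples contains a homeomorph of $S$ with $O(t^3/\epsilon^2)$ vertices.}

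Proposition~\ref{prop:lower} shows that a bounded size cannot be guaranteed with $n^{5/2+o(1)}$ triples. Both corollaries follow from Theorem~\ref{thm:main}.

\subsection*{Chains of squares}
Behrstock, Falgas-Ravry, Hagen and Susse \cite{BFHS} study the random graph near density $n^{-1/2}$, where pairs of vertices start to have common neighbours. They build a global structure from suspensions, which they call blocks. The construction repeatedly fixes a diagonal, takes unused common neighbours of its ends, and so extends a long chain of squares.

The vertex links of a $3$--graph with $n^{5/2}$ triples have this same density on average, and we also use chains of squares, glued along edges rather than diagonals, to fill cycles with discs. Inside the link of one vertex, we choose a subdivision of the $1$--skeleton of our complex in which the boundary of each triangle becomes a hexagon. We sweep across each hexagon by a chain of squares, and then fill each square with a block. In \cite{BFHS}, independence of the edges keeps the chain going. Our hypergraph is arbitrary, and two other tools are needed. First, in any graph, a path of length two can be rerouted through a random set of vertices unless one of its edges appears on a short list. Second, the hexagons can be sampled so that they rarely meet such lists.

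Several ingredients have appeared before. Filling a square with the suspension of a path through a random vertex set comes from \cite{KPTZ,Sankar1}, and placing the $1$--skeleton in a single link from \cite{KLNS,Sankar2}. The rerouting lemma uses the exponential shifts of Miller--Peng--Xu \cite{MPX}, in the manner of Elkin--Neiman \cite{EN}. Conditionally independent resampling is a standard tool in work on Sidorenko's conjecture; see \cite{CKLL}. What is new is the filling of hexagons by chains of squares, together with a distribution on skeleta for which every hexagon can be filled. This removes the need for each face to be bounded by a $4$--cycle of the link.

\subsection*{Organization of the paper}
Section~\ref{sec:defs} contains the definitions. In Section~\ref{sec:turan} we deduce the two corollaries from Theorem~\ref{thm:main}. Section~\ref{sec:detours} proves the rerouting lemma, and Section~\ref{sec:frames} constructs the random skeleton. We prove Theorem~\ref{thm:main} in Section~\ref{sec:filling}.

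\section{Definitions}\label{sec:defs}

\begin{conv}
A \emph{$3$--graph} $H$ is a set of $3$--element subsets, called \emph{triples}, of a vertex set $V$, and $|H|$ is the number of triples. Throughout, $n=|V|$. Complexes are finite and simplicial, and logarithms are natural. A path has distinct vertices, whereas a walk may repeat them. We abbreviate $U\cup\{w\}$ to $U+w$.
\end{conv}

\begin{defn}[Link, joint link]
The \emph{link} $G_u$ of a vertex $u$ is the graph on $V$ whose edges are the pairs $ab$ with $uab\in H$. We write $N_u(a)$ for the neighbourhood of $a$ in $G_u$, and $d_u(a)$ for its size. The \emph{joint link} $\Lambda_{a,c}$ is the graph on $V$ whose edges belong to both $G_a$ and $G_c$.
\end{defn}

Thus, if $a,b,c$ is a walk in $G_u$, then $ub$ is an edge of $\Lambda_{a,c}$.

\begin{defn}[Square, block]\label{defn:block}
A \emph{square} is a $4$--cycle $a,b,c,b'$. Let $a\ne c$, and let $b=w_0,w_1,\dots,w_r=b'$ be a path in $\Lambda_{a,c}$ with $r\geq2$. The triples $aw_{s-1}w_s$ and $cw_{s-1}w_s$, for $1\le s\le r$, form a disc bounded by the square $a,b,c,b'$. We call this disc a \emph{block} with \emph{ends} $a,c$.
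\end{defn}

Every simplex of a block that is not on its boundary contains one of the interior vertices $w_1,\dots,w_{r-1}$.

\begin{defn}[The complex $S_t$]
Let $S_t$ be the join of $t$ isolated points with the complete graph on $t$ vertices. It has vertices $P_1,\dots,P_t,Y_1,\dots,Y_t$, and a triangle $P_iY_jY_l$ for every $i$ and every $j<l$. We call these index triples $(i,j,l)$ the \emph{faces}. There are at most $t^3/2$ of them.
\end{defn}

\begin{lem}\label{lem:universal}
If $S$ is a $2$--complex with at most $t$ simplices, then every subdivision of $S_t$ contains a homeomorph of $S$.
\end{lem}

\begin{proof}
In the barycentric subdivision of $S$, send the barycentres of triangles to distinct vertices $P_i$, and all other barycentres to distinct vertices $Y_j$. A simplex has at most one vertex of the first kind and at most two of the second. So this embeds the barycentric subdivision as a subcomplex of $S_t$.
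\end{proof}

\section{Tur\'an numbers of $2$--complexes}\label{sec:turan}

Theorem~\ref{thm:main} says that, for integers $t\geq6$ and $h,k\geq1$, any $3$--graph with
\begin{equation}\label{eq:main}
|H|\ \geq\ 10^4\,t^6\,n^{5/2}\max\big\{\sqrt k\,n^{1/h},\ n^{1/k}\big\}
\end{equation}
contains a subdivision of $S_t$ with at most $40t^3hk$ vertices. We apply it with two choices of $h$ and $k$. In both applications we may assume that $t\geq 6$.

\begin{cor}\label{cor:exponent}
There is an absolute constant $C$ such that, for every $2$--complex $S$ with at most $t$ simplices and every $n\geq3$,
\[\exh(n,S)\leq C\,t^6\,n^{5/2}\sqrt{\frac{\log n}{\log\log n}}.\]
In particular, $\exh(n,S)=n^{5/2+o(1)}$ whenever $S$ contains a $2$--sphere.
\end{cor}

\begin{proof}
Take $h=\lceil\log n\rceil$ and $k=\lceil4\log n/\log\log n\rceil$. Then $n^{1/h}\leq e$ and $n^{1/k}\leq(\log n)^{1/4}$, so the maximum in \eqref{eq:main} is $O(\sqrt{\log n/\log\log n})$. Now apply Theorem~\ref{thm:main} and Lemma~\ref{lem:universal}. The lower bound in the last assertion is the theorem of Brown, Erd\H{o}s and S\'os.
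\end{proof}

\begin{cor}\label{cor:small}
Let $S$ be a $2$--complex with at most $t$ simplices and let $0<\epsilon<1$. For large $n$, every $n$--vertex $3$--graph with at least $n^{5/2+\epsilon}$ triples contains a homeomorph of $S$ with $O(t^3/\epsilon^2)$ vertices.
\end{cor}

\begin{proof}
Take $h=k=\lceil2/\epsilon\rceil$. The right side of \eqref{eq:main} is then at most $10^4t^6\sqrt k\,n^{5/2+\epsilon/2}$, so Theorem~\ref{thm:main} and Lemma~\ref{lem:universal} apply for large $n$.
\end{proof}

The usual deletion argument shows that the size must grow as $\epsilon\to0$.

\begin{prop}\label{prop:lower}
Let $S$ be the $2$--skeleton of the simplex on $7$ vertices, fix $K\geq7$, and put $\gamma=13/(2K+20)$. There are $3$--graphs with $\Omega(n^{5/2+\gamma})$ triples in which every homeomorph of $S$ has more than $K$ vertices.
\end{prop}

\begin{proof}
Consider a triangulation of $S$ with $v\leq K$ vertices, $e$ edges and $f$ triangles. At least $21$ edges lie in five triangles, and the other edges lie in two, so $3f\geq2e+63$. Since $v-e+f=\chi(S)=21$, we obtain $f\geq2v+21$.

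Include each triple independently with probability $\pi=cn^{-1/2+\gamma}$, where $0<c<1$. The expected number of copies of this triangulation is at most
\[n^v\pi^{2v+21}\leq c\,n^{-13+\gamma(2v+20)}\cdot n^3\pi\leq c\,n^3\pi.\]
There are finitely many such triangulations. If $c$ is small, deleting one triple from each copy leaves $\Omega(n^3\pi)$ triples in expectation.
\end{proof}

\section{Detours}\label{sec:detours}

Let $v$ be a vertex of a graph, with neighbours $w$ and $w'$. We want a short path from $w$ to $w'$ whose interior lies in a sparse random set. This can fail, for instance when $v$ is a cut vertex. The lemma below says that a few edges account for all the failures.

Fix an integer $k\geq1$ and put $\beta=(\log n)/k$. By \emph{$k$--shifts} we mean independent random variables $(s_z)_{z\in V}$ with $\Pb(s_z>a)=e^{-\beta a}$ for $a\geq0$. The shifts are \emph{bounded} if $s_z\leq2k$ for all $z$. This fails with probability at most $n\cdot n^{-2}=1/n$.

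\begin{lem}[Detours]\label{lem:detour}
Let $\Gamma$ be a graph on $V$. Let $U$ contain each vertex independently with probability $\rho>0$, and let $(s_z)$ be $k$--shifts independent of $U$. There are lists $L(v)\subseteq V$, determined by $\Gamma$, $U$ and the shifts, with the following properties. Call an edge $vw$ \emph{exceptional} if $w\in L(v)$ or $v\in L(w)$.
\begin{enumerate}[(i)]
\item For every $v$ we have $\E|L(v)|\leq n^{2/k}/\rho$.
\item Suppose that the shifts are bounded, that $vw$ and $vw'$ are distinct edges which are not exceptional, and that $v,w,w'\notin U$. Then $\Gamma$ contains a path from $w$ to $w'$, of length between $2$ and $4k+4$, with all interior vertices in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
For $W\subseteq V$ and $z\neq v$, let $d_W(v,z)$ be the least length of a path from $v$ to $z$ all of whose vertices, except possibly $v$, lie in $W$. If there is such a path, call $z$ a \emph{target} of $(v,W)$, and choose a shortest one by some fixed rule. By minimality, the chosen path contains exactly one neighbour of $v$, namely its second vertex. Put
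\[f(v,W)=\min_z\big(d_W(v,z)-s_z\big),\]
where the minimum is over all targets, and $f(v,W)=\infty$ if there are none. A target is \emph{optimal} if it attains the minimum, and \emph{near} if $d_W(v,z)-s_z\leq f(v,W)+2$. Let $\Mark(v,W)$ be the set of second vertices of the chosen paths to near targets. Finally, set
\[L(v)=\{w:\ w\in\Mark(v,U+w)\}.\]

\smallskip\noindent\textbf{Proof of (i).}
Fix $W$ and a target $z$, and condition on all shifts other than $s_z$. There is then a number $\tau\in[-\infty,\infty)$ such that $z$ is the unique optimal target exactly when $s_z>\tau$, and is near exactly when $s_z\geq\tau-2$. For an exponential variable,
\[\Pb(s_z\geq\tau-2)\leq e^{2\beta}\,\Pb(s_z>\tau).\]
Summing over $z$, the expected number of near targets is at most $e^{2\beta}=n^{2/k}$. Hence $\E|\Mark(v,U)|\leq n^{2/k}$. The law of $U+w$ is that of $U$ conditioned on $w\in U$, and $\Mark(v,U)\subseteq U$. Therefore
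\[\E|L(v)|=\sum_w\Pb\big(w\in\Mark(v,U)\mid w\in U\big)=\frac{\E|\Mark(v,U)|}{\rho}\leq\frac{n^{2/k}}{\rho}.\]

\smallskip\noindent\textbf{Proof of (ii).}
The pair $(v,U+w)$ has a target, namely $w$, so it has an optimal one. Since $w\notin L(v)$, the chosen path to this optimal target does not have $w$ as its second vertex. It therefore avoids $w$. Arguing in the same way with $v$ and $w$ exchanged, we get
\begin{equation}\label{eq:stable}
f(v,U)=f(v,U+w)<\infty,\qquad f(w,U)=f(w,U+v)<\infty.
\end{equation}
Prefixing the edge $vw$ to a path from $w$ shows that $f(v,U+w)\leq f(w,U)+1$. With \eqref{eq:stable}, this gives $f(v,U)\leq f(w,U+v)+1$.

Let $z$ be an optimal target of $(v,U)$. Then $d_{U+v}(w,z)\leq d_U(v,z)+1$, so
\[d_{U+v}(w,z)-s_z\leq f(v,U)+1\leq f(w,U+v)+2.\]
Thus $z$ is a near target of $(w,U+v)$. Since $v\notin L(w)$, the chosen path from $w$ to $z$ avoids $v$, and we conclude that $d_U(w,z)\leq d_U(v,z)+1$.

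By \eqref{eq:stable}, $v$ has a neighbour in $U$, so $f(v,U)\leq1$. As the shifts are bounded, $d_U(v,z)\leq2k+1$, and hence $d_U(w,z)\leq2k+2$. The same argument, with the same $z$, applies to $w'$. Concatenating, we get a walk from $w$ to $w'$ of length between $2$ and $4k+4$ with interior in $U$. Replacing its interior by a path with the same ends completes the proof.
\end{proof}

\section{Random frames}\label{sec:frames}

In this section $M\geq1$ and $\delta=\sqrt{Mn}$. We assume that $H$ is tripartite, with parts $Z,A,B$, and that
\begin{equation}\label{eq:clean}
|H|\geq\delta n^2,\qquad\text{and}\qquad d_u(a)\geq\delta\ \text{ whenever }d_u(a)>0.
\end{equation}
In particular, $|H|\delta\geq Mn^3$.

\begin{defn}[Basic walk]
Choose a triple $uxy$ of $H$ uniformly, where $u\in Z$, $x\in A$ and $y\in B$. Then choose $p\in N_u(x)$ and $q\in N_u(y)$ uniformly and independently. Thus $p,x,y,q$ is a walk in $G_u$. A random tuple with the law of $(u,p,x,y,q)$ is called a \emph{basic walk}.
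\end{defn}

Given a basic walk, let $y_1,y_2,\dots$ be independent samples from the conditional law of $y$ given $(u,x,q)$. The next lemma says that certain vertices are hard to guess from the others.

\begin{lem}\label{lem:lists}
Let $D>0$. In (i) and (ii), the set and the lists may be random, provided they are independent of the basic walk.
\begin{enumerate}[(i)]
\item A set of quadruples of expected size at most $Dn^3$ contains $(u,p,x,y)$ with probability at most $D/M$. The same holds for $(u,x,y,q)$.
\item Suppose that each quadruple of vertices is assigned a list of expected size at most $D$. Then $x$ lies in the list of $(u,p,y,q)$ with probability at most $D/M$. Likewise, $y$ lies in the list of $(u,p,x,q)$ with probability at most $D/M$.
\item Suppose that each quadruple of vertices is assigned a fixed list of size at most $D$. Then $q$ lies in the list of $(u,x,y_1,y_2)$ with probability at most $2\sqrt{D/M}$.
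\end{enumerate}
\end{lem}

\begin{proof}
Each possible value of $(u,p,x,y)$ has probability $1/(|H|d_u(x))\leq1/(Mn^3)$, and similarly for $(u,x,y,q)$. This proves (i).

Each possible value of $(u,p,x,y,q)$ has probability at most $1/(Mn^3d_u(y))$. There are at most $n^3$ choices of $(u,p,y)$, then $d_u(y)$ choices of $q$, and then on average at most $D$ listed choices of $x$. This proves the first statement of (ii). The second is symmetric.

For (iii), condition on $(u,x)$. Let $\nu$ and $\mu$ be the conditional laws of $y$ and $q$, and let $\kappa(b,a)=\Pb(q=a\mid u,y=b)$, so that $\kappa(b,a)\leq1/\delta$. By Bayes' rule, whenever $\mu(a)>0$,
\[\Pb(y_1=b,\ y_2=b',\ q=a\mid u,x)=\frac{\nu(b)\kappa(b,a)\,\nu(b')\kappa(b',a)}{\mu(a)}\leq\frac{\nu(b)\nu(b')}{\delta^2\mu(a)}.\]
Let $\theta=\sqrt{D/M}$. The values $a$ with $\mu(a)<\theta/n$ have total probability at most $\theta$. Summing the display over $b$, $b'$ and the remaining listed values $a$ gives at most $Dn/(\theta\delta^2)=\theta$.
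\end{proof}

\begin{defn}[Frame, skeleton]\label{defn:frame}
Let $t\geq6$. Starting from a basic walk $(u,p,x,y,q)$, sample the following vertices in order, using fresh randomness for each. All conditional laws refer to the joint law of $(u,p,x,y,q,y_1,y_2)$ defined above.
\begin{enumerate}[(1)]
\item Sample $y_1,\dots,y_t$ from the conditional law of $y$ given $(u,x,q)$.
\item For $j<l$, sample $q_{jl}$ from the conditional law of $q$ given $(u,x,y_1,y_2)$, evaluated at $(u,x,y_j,y_l)$.
\item Sample $p_1,\dots,p_t$ uniformly from $N_u(x)$.
\item For all $i,j$, sample $x_{ij}$ from the conditional law of $x$ given $(u,p,y)$, evaluated at $(u,p_i,y_j)$.
\end{enumerate}
The vertices sampled in (1)--(4) form the \emph{skeleton}. Together with $u$ and $x$, they form the \emph{frame}. The frame has at most $2+2t+t^2+\binom t2\leq2t^2$ vertices.
\end{defn}

\begin{lem}\label{lem:frame}
The frame has the following properties.
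\begin{enumerate}[(i)]
\item For every face $(i,j,l)$, both $(u,p_i,x,y_j,q_{jl})$ and $(u,p_i,x,y_l,q_{jl})$ are basic walks.
\item For all $i,j$, the quadruple $(u,p_i,x_{ij},y_j)$ has the law of $(u,p,x,y)$.
\item The skeleton vertices are distinct with probability at least $1-6t^4M^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
By construction, $(u,x,y_j,y_l,q_{jl})$ has the law of $(u,x,y_1,y_2,q)$. So both $(u,x,y_j,q_{jl})$ and $(u,x,y_l,q_{jl})$ have the law of $(u,x,y,q)$. Given these variables, $p_i$ is uniform in $N_u(x)$, which proves (i). In particular $(u,p_i,y_j)$ has the law of $(u,p,y)$, and (ii) follows.

For (iii), call a sampled value \emph{heavy} if it has probability greater than $M^{-1/3}$ under the conditional law from which it is drawn. Each such law has at most $M^{1/3}$ heavy values. By Lemma~\ref{lem:lists}(i), each $y_j$ and each $x_{ij}$ is heavy with probability at most $M^{-2/3}$. By Lemma~\ref{lem:lists}(iii), each $q_{jl}$ is heavy with probability at most $2M^{-1/3}$. No $p_i$ is heavy, because $\delta\geq\sqrt M$.

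The probability that a sampled value is not heavy and equals a specified earlier vertex is at most $M^{-1/3}$. Thus any two skeleton vertices coincide with probability at most $3M^{-1/3}$. There are at most $2t^4$ pairs.
\end{proof}

When the skeleton vertices are distinct, the paths $p_i,x_{ij},y_j$ and $y_j,q_{jl},y_l$ form a subdivision in $G_u$ of the $1$--skeleton of $S_t$. The boundary of the face $(i,j,l)$ becomes the hexagon
\begin{equation}\label{eq:hexagon}
p_i,\ x_{ij},\ y_j,\ q_{jl},\ y_l,\ x_{il}.
\end{equation}

\begin{rem}
The vertex $q_{jl}$ is conditioned on $x$ as well as on $u,y_j,y_l$. This is what gives Lemma~\ref{lem:frame}(i). If $q_{jl}$ were simply a uniform common neighbour of $y_j$ and $y_l$ in $G_u$, the walk $p_i,x,y_j,q_{jl}$ could be atypical when the degrees are irregular, and Lemma~\ref{lem:lists} would not apply to it.
\end{rem}

\section{Filling the frame}\label{sec:filling}

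\begin{thm}\label{thm:main}
Let $t\geq6$ and $h,k\geq1$ be integers. Every $3$--graph $H$ on $n\geq 3$ vertices with
\[|H|\ \geq\ 10^4\,t^6\,n^{5/2}\max\big\{\sqrt k\,n^{1/h},\ n^{1/k}\big\}\]
contains a subdivision of $S_t$ with at most $40t^3hk$ vertices.
\end{thm}

We first describe the strategy. Each hexagon \eqref{eq:hexagon} is divided into three squares by the edges joining $x$ to $p_i$, $y_j$ and $y_l$, and each of these squares is coned off by $u$. The difficulty is that all the faces use the same $x$ and the same $u$. We remove these two vertices in turn by Lemma~\ref{lem:detour}. Rerouting the path $y_j,x,y_l$ replaces the three squares by a chain of squares avoiding $x$. Rerouting a path through $u$ in a joint link then fills each square with a block. Two random colourings keep all these pieces disjoint.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[M=10^6t^{12}\max\{kn^{2/h},\,n^{2/k}\},\qquad\delta=\sqrt{Mn},\qquad K=9t^3k,\qquad\eta=\frac1{100t^2}.\]
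The hypothesis says that $|H|\geq10\delta n^2$. Since $|H|\le n^3$, it also forces $n\geq100$.

A random partition of $V$ into three parts separates a given triple with probability $2/9$, so $H$ has a tripartite subgraph with at least $2\delta n^2$ triples. As long as some pair lies in at least one but fewer than $\delta$ triples, delete those triples. This removes at most $\delta\binom n2$ triples in total. We may therefore assume that $H$ is tripartite and satisfies \eqref{eq:clean}.

\smallskip\noindent\textbf{Step 1: inner colours.}
Independently give each vertex at most one \emph{inner colour} from $\{1,\dots,K\}$, each colour having probability $\eta/K$. Choose independent $h$--shifts. Apply Lemma~\ref{lem:detour} to every joint link $\Lambda_{a,c}$ and every inner colour class, using these shifts.

Let $u\in Z$, and let $a,b,c$ be a walk in $G_u$. Call the quadruple $(u,a,b,c)$ \emph{sound} if the edge $ub$ of $\Lambda_{a,c}$ is exceptional for at most $K/4$ inner colours, and \emph{unsound} otherwise.

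For a given pair $(a,c)$ and a given colour, the expected number of exceptional edges is at most $n\cdot n^{2/h}K/\eta$. Each such edge corresponds to at most one quadruple, as $u\in Z$ and $b\notin Z$. An unsound quadruple is counted for more than a quarter of the colours, so
\begin{equation}\label{eq:unsound}
\E\,\#\{\text{unsound quadruples}\}\leq\frac{4Kn^{2/h}}{\eta}\,n^3.
\end{equation}

\smallskip\noindent\textbf{Step 2: outer colours.}
For $u\in Z$, $p\in B$ and $q\in A$, define a graph $\Omega_{u,p,q}$ on $V$. Its edges are the pairs $ab$, with $a\in A$ and $b\in B$, such that
\begin{itemize}
\item $p,a,b,q$ is a walk in $G_u$;
\item $(u,p,a,b)$ and $(u,a,b,q)$ are sound; and
\item neither $a$ nor $b$ has an inner colour.
\end{itemize}

Independently of Step 1, give each vertex independently at most one \emph{outer colour}. The outer colours are the faces of $S_t$, and each has probability $\eta/t^3$. Choose independent $k$--shifts. Conditionally on Step 1, apply Lemma~\ref{lem:detour} to every graph $\Omega_{u,p,q}$ and every outer colour class, using these shifts. Each resulting list has expected size at most $t^3n^{2/k}/\eta$.

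\smallskip\noindent\textbf{Step 3: choosing the frame.}
Sample a frame independently of Steps 1 and 2. We claim that the following hold simultaneously with positive probability.
\begin{enumerate}[(a)]
\item The skeleton vertices are distinct.
\item No frame vertex has an inner or an outer colour.
\item Both families of shifts are bounded.
\item The quadruples $(u,p_i,x_{ij},y_j)$ and $(u,p_i,x,y_j)$ are sound for all $i,j$. So are $(u,x,y_j,q_{jl})$ and $(u,x,y_l,q_{jl})$ for all $j<l$.
\item For every face $(i,j,l)$, neither $xy_j$ nor $xy_l$ is an exceptional edge of $\Omega_{u,p_i,q_{jl}}$ for the outer colour $(i,j,l)$.
\end{enumerate}

By Lemma~\ref{lem:frame}(iii), (a) fails with probability at most $0.06$. Condition (b) fails with probability at most $2t^2\cdot2\eta=0.04$, and (c) with probability at most $2/n\leq0.02$.

Condition (d) concerns at most $3t^2$ quadruples. By Lemma~\ref{lem:frame}, each has the law of $(u,p,x,y)$ or of $(u,x,y,q)$. By Lemma~\ref{lem:lists}(i) and \eqref{eq:unsound}, (d) fails with probability at most
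\[3t^2\cdot\frac{4Kn^{2/h}}{\eta M}=\frac{10800\,t^7kn^{2/h}}{M}<0.02.\]

Condition (e) concerns at most $t^3$ edges. If $xy_j$ is exceptional in $\Omega_{u,p_i,q_{jl}}$, then either $x$ lies in a list indexed by $(u,p_i,y_j,q_{jl})$, or $y_j$ lies in a list indexed by $(u,p_i,x,q_{jl})$. The same is true of $xy_l$. These lists are independent of the frame. By Lemmas~\ref{lem:frame}(i) and~\ref{lem:lists}(ii), (e) fails with probability at most
\[t^3\cdot\frac{2t^3n^{2/k}}{\eta M}=\frac{200\,t^8n^{2/k}}{M}<0.01.\]

The five bounds sum to less than $1$. Fix an outcome satisfying (a)--(e).

\smallskip\noindent\textbf{Step 4: chains of squares.}
Consider a face $(i,j,l)$, and write $p=p_i$ and $q=q_{jl}$ for the rest of this step. By (b) and (d), both $xy_j$ and $xy_l$ are edges of $\Omega_{u,p,q}$. By (a), (b), (c) and (e), Lemma~\ref{lem:detour}(ii) applies to them. It gives a path
\[y_j=b_0,\ a_1,\ b_1,\ \dots,\ a_r,\ b_r=y_l\]
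in $\Omega_{u,p,q}$, with $2\leq2r\leq4k+4$. Its interior vertices have outer colour $(i,j,l)$. They have no inner colour, by the definition of $\Omega_{u,p,q}$.

Put $a_0=x_{ij}$ and $a_{r+1}=x_{il}$. By (a) and (b), the vertices $p,q,a_0,b_0,\dots,b_r,a_{r+1}$ are distinct. Consider the $2r+1$ squares of $G_u$
\begin{align}
&p,\ a_s,\ b_s,\ a_{s+1}&&(0\leq s\leq r),\label{eq:upper}\\
&a_s,\ b_{s-1},\ q,\ b_s&&(1\leq s\leq r).\label{eq:lower}
\end{align}
Draw the path $a_0,b_0,a_1,\dots,b_r,a_{r+1}$ horizontally, with $p$ above it joined to every $a_s$, and $q$ below it joined to every $b_s$. The squares \eqref{eq:upper} and \eqref{eq:lower} are the bounded regions of this plane graph. They tile a disc with boundary $p,a_0,b_0,q,b_r,a_{r+1}$, which is the hexagon \eqref{eq:hexagon}. Every interior edge of the tiling has an endpoint among the interior vertices $a_1,b_1,\dots,a_r$.

Each of these squares is written in the form $a,b,c,b'$ with both $(u,a,b,c)$ and $(u,a,b',c)$ sound. For \eqref{eq:upper}, these quadruples are $(u,p,a_s,b_s)$ and $(u,p,a_{s+1},b_s)$. For \eqref{eq:lower}, they are $(u,a_s,b_{s-1},q)$ and $(u,a_s,b_s,q)$. The two quadruples involving $a_0$ or $a_{r+1}$ are sound by (d). All the others are sound by the definition of $\Omega_{u,p,q}$.

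Do this for every face. Different faces have different outer colours, so their tilings have disjoint interiors. The total number of squares is at most $(4k+5)t^3/2\leq K/2$.

\smallskip\noindent\textbf{Step 5: blocks.}
Let $a,b,c,b'$ be one of the squares. By soundness, there are at least $K/2$ inner colours for which neither $ub$ nor $ub'$ is exceptional in $\Lambda_{a,c}$. Since there are at most $K/2$ squares, we can greedily assign to each square such a colour, with no colour used twice.

None of $u,b,b'$ has an inner colour. So Lemma~\ref{lem:detour}(ii) gives a path from $b$ to $b'$ in $\Lambda_{a,c}$, of length between $2$ and $4h+4$, whose interior has the assigned colour. By Definition~\ref{defn:block}, this path yields a block in $H$ bounded by the square.

Interior vertices of different blocks have different inner colours, and no vertex of the skeleton or of the tilings has an inner colour. Hence the blocks fill the squares with pairwise disjoint interiors, which also avoid the vertices and edges of all the tilings. Each hexagon \eqref{eq:hexagon} now bounds a triangulated disc in $H$. These discs have disjoint interiors and meet the subdivided $1$--skeleton only in their boundaries. Their union is a subdivision of $S_t$, and its number of vertices is at most
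\[2t^2+\frac{t^3}2(4k+3)+\frac K2(4h+3)\leq40t^3hk.\qedhere\]
\end{proof}

\begin{rem}\label{rem:log}
The logarithmic factor in Corollary~\ref{cor:exponent} comes only from Step 5. Each square is given its own inner colour, so $M$ must exceed the length of the chains. Step 4 alone works with $M$ depending only on $t$, and with chains of length $O(\log n)$. To reach $O(n^{5/2})$ along these lines, one would need to choose the blocks along a chain disjointly without reserving a colour for each. We do not know how to do this.
\end{rem}

\begin{rem}
Long, Narayanan and Yap \cite{LNY} proved that in every dimension there is a universal exponent smaller than the trivial one. It would be interesting to know whether it always equals the Tur\'an exponent of the sphere. Mader's theorem gives this in dimension one, and Corollary~\ref{cor:exponent} gives it in dimension two.
\end{rem}

\end{document}
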